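\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}

\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Continuity of the propagator kernel\\
and convergence of the Feynman integral\\
for many-body Coulomb systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
For any system of $N$ particles with Coulomb interactions we prove that the
unitary group $e^{-itH}$ has an integral kernel which is jointly continuous
for $t\ne0$ and is bounded by $C|t|^{-3N/2}$ on bounded time intervals.
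Feynman's time-sliced path integral converges to this kernel uniformly in both
space variables. Continuity and the kernel bound hold for a real-time analogue
of the Kato class, at all complex times in the closed right half-plane, and
also in a uniform magnetic field up to the first focal time. For weak
short-range interactions we obtain the $N$-body dispersive estimate for all
times. The proof uses Weyl's inequality between eigenvalues and singular
values in place of the Markov property.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

An atom or a molecule is described by an operator of the form
\begin{equation}\label{Ham}
H=-\sum_{j=1}^N\frac{\Delta_j}{2m_j}
+\sum_{j<l}\frac{e_je_l}{|r_j-r_l|}
+\sum_{j,k}\frac{e_jZ_k}{|r_j-R_k|}
\end{equation}
in $L^2(\RR^{3N})$. Many quantities attached to such an operator are values of
integral kernels at single points, so one first has to know that these kernels
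are continuous. For the heat kernel, the Green function and the spectral
projections this is well understood. Simon~\cite{Sim} treated potentials of
the Kato class, and magnetic fields were included in~\cite{BHL,BLM}.
Br\"uning, Geyler and Pankrashkin~\cite{BGP}, whose work is our starting point,
dealt with manifolds of bounded geometry by operator methods. They asked about
the Kato class in that setting, which has since been studied
in~\cite{KT,Gun}. All these results concern operators $f(H)$ with a function
$f$ that decays at infinity.

The kernel which carries the dynamics is that of $e^{-itH}$. Here $f$ does not
decay, and neither positivity nor the Wiener measure is available. The
continuity of this kernel for singular potentials is among the questions left
open in~\cite{Sim}. Positive answers are known for smooth potentials of
moderate growth~\cite{Fuj,Zel,Y91} and for Fourier transforms of finite
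measures~\cite{Ito,AHK}. Yajima~\cite{Y98} proved boundedness and continuity
for a class of singular potentials which contains the Coulomb potential of
\emph{one} particle in $\RR^3$. The related dispersive estimate from $L^1$ to
$L^\infty$ has a large literature for one particle in a decaying potential,
see e.g.~\cite{JSS,RoS,BG}. The Kato condition alone does not give this
estimate: from dimension four on, it can fail for continuous compactly
supported potentials~\cite{GV}.

The potential in~\eqref{Ham} is singular along planes of codimension three in
$\RR^{3N}$ and does not decay along them, so it falls outside these results.
Strichartz estimates are available for many-body operators~\cite{Y16,Hong},
but they give no pointwise information. As far as we know, it has not been
shown even for helium that the kernel of $e^{-itH}$ is a locally bounded
function. In this paper we prove that, in mass-weighted coordinates and for
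arbitrary $N$, masses and charges, the kernel is
\begin{equation}\label{Res1}
(2\pi it)^{-3N/2}e^{i|x-y|^2/2t}\,a(x,y;it),\qquad
|a-1|\le C|t|^{1/2}e^{C|t|},
\end{equation}
with a jointly continuous amplitude $a$. The exponent $1/2$ is sharp. The
representation holds at all complex times in the closed right half-plane, and
it yields a pointwise Weyl law with a sharp remainder. Continuity and
boundedness of $a$ hold for a large class of potentials and, up to the first
focal time, in a uniform magnetic field. For small short-range pair potentials
the bound is uniform in time. Asymptotic completeness~\cite{IO} and Strichartz
estimates~\cite{Hong} were known at weak coupling, but we know of no earlier
global $L^1\to L^\infty$ estimate for interacting systems of this kind.

Our second result concerns Feynman's formula~\cite{Fey}, which represents the
kernel as the limit for $n\to\infty$ of
\begin{equation}\label{Res2}
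(2\pi i\eps)^{-3Nn/2}\int
\exp\Big(i\sum_{l=1}^{n}\frac{|x_l-x_{l-1}|^2}{2\eps}
-i\eps\sum_{l=1}^{n-1}V(x_l)\Big)\,dx_1\dots dx_{n-1},
\end{equation}
where $V$ is the potential, $\eps=t/n$, $x_0=y$ and $x_n=x$.
Nelson~\cite{Nel} proved the strong convergence of the corresponding operators
in $L^2$. Convergence of the kernels is known for smooth potentials, with a
different slicing~\cite{Fuj}, and for bounded continuous potentials of the
Sj\"ostrand class~\cite{NT}. We prove that for every operator~\eqref{Ham} the
integrals~\eqref{Res2} converge uniformly on $\RR^{3N}\times\RR^{3N}$.

The method is the following. We write the potential as a superposition of
Gaussians, as is customary in quantum chemistry~\cite{Sing}. Each term of the
Dyson series then becomes a superposition of explicit Gaussian integrals. For
Fourier transforms of measures such expansions go back to~\cite{Ito,AHK}, and
they were used for singular one-dimensional potentials in~\cite{KS}. In
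imaginary time the series is summed by Khas'minskii's lemma, which rests on
positivity and on the Markov property~\cite{AS}. The new step is
Lemma~\ref{mainlem}: in real time, the modulus of a term is still bounded by a
product with one factor for each collision. This follows from Weyl's
inequality for a block triangular matrix. The bound does not depend on the
relative position of the collision planes, which is why any number of
particles can be treated.

Section~\ref{sec1} introduces the operators and the class of potentials.
Section~\ref{sec2} contains the estimate for products of Gaussians. In
Section~\ref{sec3} we sum the resulting series and estimate a single time
slice. The main results, Theorems~\ref{main} and~\ref{feyn}, are stated and
proved in Section~\ref{sec4}. Section~\ref{sec5} describes what remains open.

\section{Preliminaries}\label{sec1}

\subsection{Operators and kernels.}
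We work in $L^2(\RR^\nu)$. The product $x\cdot y$ is bilinear, also for complex
vectors, and $\|T\|_{p,q}$ is the norm of $T$ from $L^p$ to $L^q$. A locally
integrable function $K$ is a \emph{kernel} of a bounded operator $T$ if
$\langle h,Tf\rangle=\iint\overline{h(x)}K(x,y)f(y)\,dx\,dy$ for all
$f,h\in C_0^\infty$.

We consider two choices of an unperturbed operator $H_0$ and of a set $\cZ$ of
times. In both, $P_0(x,y;\zeta)$ denotes the kernel of $e^{-\zeta H_0}$ for
$\zeta\in\cZ$.

\begin{description}
\item[(F)] \emph{The free case.} Here $H_0=-\frac12\Delta$,
$\cZ=\{\zeta\ne0:\Re\zeta\ge0\}$, and
\[
P_0(x,y;\zeta)=(2\pi\zeta)^{-\nu/2}e^{-|x-y|^2/2\zeta}.
\]
We put $\kappa=1$.

\item[(M)] \emph{The magnetic case.} Here
$H_0=\frac12(-i\nabla-Ax)^2+\frac12\,\Omega x\cdot x$ with real matrices
$A=-A^T$ and $\Omega=\Omega^T\ge0$. The action of a path $\phi$ is
\[
S_t[\phi]=\int_0^t\Big(\tfrac12|\dot\phi|^2+\dot\phi\cdot A\phi
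-\tfrac12\,\Omega\phi\cdot\phi\Big)\,ds .
\]
The \emph{first focal time} $t_*>0$ is the supremum of those $t$ for which
$S_t$ is positive definite on the paths with $\phi(0)=\phi(t)=0$. We put
$\cZ=\{it:0<t<t_*\}$ and $\kappa=1+|\zeta|\,\|A\|$. For $t<t_*$ a unique
classical path joins $y$ to $x$ in time $t$. If $S_t(x,y)$ is its action, then
the Mehler--Van Vleck formula reads $P_0(x,y;it)=c(t)e^{iS_t(x,y)}$ with a
continuous $c(t)\ne0$, see e.g.~\cite{Hor}.
\end{description}
For particles in a uniform magnetic field, $t_*$ is the shortest cyclotron
period. Negative times in case (M) are reached by taking adjoints. By
Wirtinger's inequality,
\begin{equation}\label{Wirt}
2S_t[\phi]\le\kappa\int_0^t|\dot\phi|^2\,ds\qquad
\text{if }\phi(0)=\phi(t)=0 .
\end{equation}
In both cases $\gamma(s)$, $0\le s\le1$, is the classical path from $y$ to $x$
with time rescaled to $[0,1]$. Thus $\gamma(s)=y+s(x-y)$ in case (F).

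If an operator has a kernel of the form $P_0(x,y;\zeta)\,a(x,y)$, we call $a$
its \emph{amplitude}.

\subsection{Gaussian mixtures.}
By a \emph{Gaussian} we mean a function $g=e^{-q}$, where $q$ is a polynomial
of degree at most two with a real Hessian $Q$ and with $\Re q\ge0$ on
$\RR^\nu$. Equivalently,
\begin{equation}\label{Gauss}
g(x)=\exp\Big(-\tfrac12Q(x-c)\cdot(x-c)+i\xi\cdot x-b\Big),
\end{equation}
with $Q\ge0$, $c,\xi\in\RR^\nu$ and $\Re b\ge0$. The matrix $Q$ may be
degenerate. We call it the Hessian of $g$ and put
\[
D(u,g)=\det(1+u^2Q^2)^{-1/4},\qquad u>0.
\]
This quantity does not increase when $u$ or $Q$ increases.

A \emph{mixture} is a function $F=\int g\,d\mu(g)$ together with a positive
Borel measure $\mu$ on the set of Gaussians. Its \emph{mass} is the total mass
of $\mu$, and it is \emph{finite} if the mass is finite. Its \emph{weight} is
the nonincreasing function
\[
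w(u)=\int D(u,g)\,d\mu(g).
\]
A finite mixture is the Fourier transform of a finite complex measure, and
every such transform is a finite mixture with $Q=0$. Under addition, masses
and weights add. A product of Gaussians is a Gaussian whose Hessian is the sum
of the Hessians. Hence:

\begin{description}
\item[(P)] The product of a mixture of weight $w$ and a mixture of mass $M$
is a mixture of weight at most $Mw$. Masses multiply.
\end{description}

For a nonincreasing function $w\ge0$ and $\beta\ge0$ we put
\[
\theta_w(\beta)=2\int_0^\infty e^{-\beta u}\,w(u/2)\,du .
\]

\subsection{Admissible potentials.}
We call a potential $V$ \emph{admissible}, and write $V\in\cG(\RR^\nu)$, if it
is a mixture whose weight satisfies
\begin{equation}\label{adm}
\int_0^1w(u)\,du<\infty .
\end{equation}
Then $\theta_w(\beta)$ is finite for $\beta>0$ and tends to zero as
$\beta\to\infty$.

Condition~\eqref{adm} is a real-time form of the Kato condition
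$\big\|\int_0^Te^{u\Delta/2}|V|\,du\big\|_\infty\to0$, $T\to0$. Indeed,
$e^{u\Delta/2}|g|\le\det(1+uQ)^{-1/2}\le D(u,g)$, so that
$\overline V=\int|g|\,d\mu$ satisfies
\begin{equation}\label{Kato}
e^{u\Delta/2}\,\overline V\le w(u).
\end{equation}
In particular, the integral defining $V$ converges absolutely a.e., and $V$
belongs to the Kato class.

If $V$ is real, we average $\mu$ with its image under complex conjugation.
This changes neither $V$ nor $w$. For $\rho>0$, let $V_\rho$ be the mixture
obtained by restricting $\mu$ to $\|Q\|\le\rho^{-2}$. It is real, and it is
finite because $w(1)<\infty$. The weight $w^\rho$ of the remaining part
$V-V_\rho$ satisfies $\theta_{w^\rho}(\beta)\to0$ as $\rho\to0$ for every
$\beta>0$, by dominated convergence.

\begin{lem}\label{sa}
Let $V\in\cG(\RR^\nu)$ be real. Then the form sum $H=H_0+V$ is self-adjoint
and bounded below. For $\Re\zeta\ge0$ we have
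$e^{-\zeta(H_0+V_\rho)}\to e^{-\zeta H}$ strongly as $\rho\to0$.
\end{lem}

\begin{proof}
By~\eqref{Kato},
$\|(-\frac12\Delta+\beta)^{-1}\overline V\|_\infty\le\theta_w(\beta)$. The
Schur test and the diamagnetic inequality give
$\overline V\le\theta_w(\beta)(H_0+\beta)$ in the sense of forms, cf.~\cite{Sim}.
So $V$ and all $V_\rho$ are form bounded with relative bound zero, uniformly
in $\rho$. In the same way, $|V-V_\rho|\le\theta_{w^\rho}(1)(H_0+1)$. Hence
the operators $H_0+V_\rho$ have a common lower bound and converge to $H$ in
the norm resolvent sense. The last assertion follows,
see~\cite[Theorems VIII.20 and VIII.25]{RS}.
\end{proof}

The class $\cG$ is a linear space. By (P) it is stable under multiplication by
Fourier transforms of finite measures. Further examples are given by the next
lemma. In it, $v=\sum_{j\in\mathbb Z}v_j$ is a Littlewood--Paley decomposition
with $\widehat v_j$ supported in $|\eta|\le2^j$, and
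$\|v\|_{\dot B^{d-2}_{1,1}}=\sum_j2^{j(d-2)}\|v_j\|_1$. For $d\ge3$ this norm
is invariant under the scaling $v(z)\mapsto\lambda^2v(\lambda z)$, up to
equivalence, and it is finite for $v\in W^{d-1,1}(\RR^d)$.

\begin{lem}\label{ex}
\begin{enumerate}
\item[$(1)$] Let $v\in\cG(\RR^d)$, $c\in\RR^d$, and let
$\pi:\RR^\nu\to\RR^d$ be linear with $\pi\pi^T=1$. Then $v(\pi x-c)$ belongs
to $\cG(\RR^\nu)$ and has the same weight as $v$.

\item[$(2)$] Let $v(z)=\int_0^\infty e^{-\tau|z|^2/2}\,d\mu(\tau)$ on $\RR^d$
with $\mu\ge0$. Then $v$ is admissible if and only if it belongs to the Kato
class. In particular, $|z|^{-s}$ is admissible for $0<s<\min(2,d)$, and so is
the Yukawa potential in $\RR^3$.

\item[$(3)$] If $d\ge3$ and $v\in\dot B^{d-2}_{1,1}(\RR^d)$, then $v$ is
admissible with a weight such that
$\theta_w(0)\le C_d\|v\|_{\dot B^{d-2}_{1,1}}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The matrices $\pi^TQ\pi$ and $Q$ have the same nonzero eigenvalues.

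(2) Necessity follows from~\eqref{Kato}. For sufficiency note that
\[
w(u)=\int(1+u^2\tau^2)^{-d/4}d\mu\le2^{d/4}\int(1+u\tau)^{-d/2}d\mu
=2^{d/4}(e^{u\Delta/2}v)(0).
\]

(3) Take $\chi\in C_0^\infty$ equal to one on the unit ball, and define $h_j$
by $\widehat h_j(\eta)=\chi(2^{-j}\eta)\,e^{4^{-j}|\eta|^2/2}\,\widehat v_j(\eta)$.
By scaling, $\|h_j\|_1\le C\|v_j\|_1$. The function $v_j$ is the convolution of
$h_j$ with the normal density of variance $4^{-j}$. Thus it is a mixture of
mass at most $C2^{jd}\|v_j\|_1$ of Gaussians with $Q=4^j$. For these,
$\int_0^\infty D(u,g)\,du=C4^{-j}$ because $d\ge3$. Now sum over $j$.
\end{proof}

\subsection{Many-body potentials.}
Let $\nu=Nd$ and $x=(x_1,\dots,x_N)$ with $x_j\in\RR^d$. A \emph{many-body
potential} is a finite sum
\begin{equation}\label{MB}
V(x)=\sum_\alpha v_\alpha\big(z_\alpha(x)\big),\qquad
z_\alpha(x)=\sum_{j=1}^N\omega_{\alpha,j}\,x_j-c_\alpha,
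\end{equation}
where $\omega_\alpha\in\RR^N$ are unit vectors and $c_\alpha\in\RR^d$. By
Lemma~\ref{ex}(1), $V$ is admissible if all $v_\alpha$ are, and its weight is
the sum of their weights.

We call $V$ a \emph{Coulomb potential} if $d=3$ and
$v_\alpha(z)=q_\alpha/|z|$ with real $q_\alpha$. We then put
$Z=\sum_\alpha|q_\alpha|$. The substitution $x_j=\sqrt{m_j}\,r_j$ turns
\eqref{Ham} into $-\frac12\Delta+V$ with such a $V$. We use the representation
\[
\frac1{|z|}=\sqrt{\frac2\pi}\int_0^\infty e^{-r^2|z|^2/2}\,dr,
\]
and denote by $W_\rho(z)$ the same integral taken over $0<r<1/\rho$. Then
$V_\rho=\sum_\alpha q_\alpha W_\rho(z_\alpha)$ has mass at most $Z/\rho$.
Since $\int_0^\infty(1+r^4)^{-3/4}dr\le3/2$, we have
\begin{equation}\label{Cw}
w(u)=Z\sqrt{\frac2\pi}\int_0^\infty\frac{dr}{(1+u^2r^4)^{3/4}}
\le\frac32\sqrt{\frac2\pi}\,\frac{Z}{\sqrt u},\qquad
\theta_w(\beta)\le\frac{6Z}{\sqrt\beta}.
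\end{equation}
Integrating over $r>1/\rho$ only, we get
\begin{equation}\label{Ctail}
w^\rho(u)\le CZ\min\big(u^{-1/2},\rho^2u^{-3/2}\big)
\le CZ\rho^{1/2}u^{-3/4}.
\end{equation}

\subsection{Weyl's inequality.}
We need the following theorem of Weyl~\cite{Weyl}; see
also~\cite[Chapter~1]{SimT}.

\begin{thm}\label{weyl}
Let $X$ be a square matrix with eigenvalues $\lambda_i$ and singular values
$\varsigma_i$, counted with multiplicity. Let $f$ be continuous and
nondecreasing on $[0,\infty)$, with $f(0)=0$ and with $u\mapsto f(e^u)$
convex. Then $\sum_if(|\lambda_i|)\le\sum_if(\varsigma_i)$.
\end{thm}

\section{Auxiliary results concerning Gaussians}\label{sec2}

Let $\zeta\in\cZ$ and $0=s_0<s_1<\dots<s_k<s_{k+1}=1$. For bounded functions
$F_1,\dots,F_k$ put
\[
T_s(F_1,\dots,F_k)=e^{-\zeta(1-s_k)H_0}F_k\,e^{-\zeta(s_k-s_{k-1})H_0}
F_{k-1}\cdots F_1\,e^{-\zeta s_1H_0}.
\]
Define a $k\times k$ matrix $G$ and numbers $\sigma_j$ by
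\[
G_{jl}=\min(s_j,s_l)-s_js_l,\qquad
\sigma_j=\frac{(s_j-s_{j-1})(1-s_j)}{1-s_{j-1}} .
\]
These are the covariance of the Brownian bridge at the times $s_j$ and its
successive conditional variances. The first lemma is the usual formula for a
forced quadratic system.

\begin{lem}\label{kick}
There is a real symmetric $k\nu\times k\nu$ matrix $\mathsf C$, depending
continuously on $s$ and $\zeta$, with the following properties. We have
$\mathsf C\ge\kappa^{-1}G\otimes1$, with equality in case {\rm(F)}. For
$F_j(x)=e^{i\eta_j\cdot x}$ with $\eta=(\eta_1,\dots,\eta_k)\in\RR^{k\nu}$,
the operator $T_s(F_1,\dots,F_k)$ has the amplitude
\begin{equation}\label{kickf}
\exp\Big(i\sum_{j=1}^k\eta_j\cdot\gamma(s_j)
-\frac\zeta2\,\mathsf C\eta\cdot\eta\Big).
\end{equation}
\end{lem}

\begin{proof}
Multiply each $F_j$ by $e^{-\delta|x|^2}$ with $\delta>0$. The kernel of $T_s$
is then an absolutely convergent integral over $k$ intermediate points, which
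we write as $\gamma(s_j)+h_j$. The path $\gamma$ is a critical point of a
quadratic action. Hence the product of the $k+1$ unperturbed kernels equals
\[
\mathrm{const}\cdot P_0(x,y;\zeta)\,
\exp\big(-\Gamma h\cdot h/2\zeta\big),
\]
where the constant and the real symmetric matrix $\Gamma$ depend only on $s$
and $\zeta$.

In case (F), with $h_0=h_{k+1}=0$,
\[
\Gamma h\cdot h=\sum_{j=1}^{k+1}\frac{|h_j-h_{j-1}|^2}{s_j-s_{j-1}},
\qquad\text{that is,}\quad\Gamma=G^{-1}\otimes1 .
\]
In case (M), with $\zeta=it$, the number $\Gamma h\cdot h$ is the minimum of
$2tS_t[\phi]$ over the paths with $\phi(0)=\phi(t)=0$ and $\phi(ts_j)=h_j$. It
is positive for $h\ne0$ because $t<t_*$. Applying~\eqref{Wirt} to the
piecewise linear path, we get $\Gamma\le\kappa\,G^{-1}\otimes1$.

Put $\mathsf C=\Gamma^{-1}$ and let $\delta\to0$. The operators converge
strongly. The Gaussian integrals converge, locally uniformly in $x$ and $y$,
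to a multiple of $P_0$ times~\eqref{kickf}. The multiple does not depend on
$\eta$, and the choice $\eta=0$ shows that it equals one.
\end{proof}

All later estimates rest on the next lemma.

\begin{lem}\label{mainlem}
Let $F_1,\dots,F_k$ be finite mixtures with weights $w_1,\dots,w_k$. Then
$T_s(F_1,\dots,F_k)$ has an amplitude $I$ which is continuous in
$(x,y,\zeta,s)$, is bounded by the product of the masses, and satisfies
\begin{equation}\label{mainest}
|I|\le\prod_{j=1}^kw_j\big(|\zeta|\sigma_j/\kappa\big).
\end{equation}
\end{lem}

\begin{proof}
Each $F_j$ is the Fourier transform of a measure whose total variation does
not exceed the mass of $F_j$. So $I$ is the integral of~\eqref{kickf} against
the product of these measures. The function~\eqref{kickf} has modulus at most
one, which gives the continuity and the first bound. By multilinearity it
suffices to prove~\eqref{mainest} for single Gaussians $F_j=g_j$, with $w_j$
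replaced by $D(\cdot,g_j)$.

\medskip

\emph{Step 1: reduction to a determinant.} Write $g_j$ as in~\eqref{Gauss} and
put $B_j=Q_j^{1/2}$. Then
\[
g_j(x)=(2\pi)^{-\nu/2}\int_{\RR^\nu}
\exp\Big(-\tfrac12|Y|^2+iB_jY\cdot(x-c_j)+i\xi_j\cdot x-b_j\Big)\,dY .
\]
Let $B=\bigoplus_jB_j$ and $\xi=(\xi_1,\dots,\xi_k)$. By Lemma~\ref{kick},
$I=(2\pi)^{-k\nu/2}\int_{\RR^{k\nu}}e^{-\varphi(Y)}dY$, where
\[
\varphi(Y)=\tfrac12|Y|^2+\tfrac\zeta2\,\mathsf C(\xi+BY)\cdot(\xi+BY)
+\sum_jb_j+i\ell(Y)
\]
and $\ell$ is a real affine function. We have $\Re\varphi\ge0$ for real $Y$.
The Hessian of $\varphi$ is $\mathsf M=1+\zeta B\mathsf CB$, and
$\Re\mathsf M\ge1$. If $Y_*$ is the complex critical point of $\varphi$, then
\[
|I|=|\det\mathsf M|^{-1/2}\,e^{-\Re\varphi(Y_*)} .
\]
Taylor's formula at $Y_*$ gives
$\varphi(\Re Y_*)=\varphi(Y_*)-\frac12\mathsf M\Im Y_*\cdot\Im Y_*$. Therefore
$\Re\varphi(Y_*)\ge\Re\varphi(\Re Y_*)\ge0$, and so
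\begin{equation}\label{det1}
|I|\le|\det(1+\zeta B\mathsf CB)|^{-1/2}.
\end{equation}

\emph{Step 2: a triangular factorization.} Let $L$ be the lower triangular
matrix with entries
\[
L_{jl}=\sqrt{\sigma_l}\;\frac{1-s_j}{1-s_l},\qquad l\le j .
\]
Since $\sigma_l(1-s_l)^{-2}=(1-s_l)^{-1}-(1-s_{l-1})^{-1}$, a telescoping sum
shows that $LL^T=G$. Put $X=B(L\otimes1)$. Then
$B\mathsf CB\ge\kappa^{-1}XX^T$. The matrix $X$ is block triangular with
diagonal blocks $\sqrt{\sigma_j}\,B_j$, so its eigenvalues $\lambda_i$ are
those of these blocks.

\medskip

\emph{Step 3: the lower bound for the determinant.} Put $r=|\zeta|/\kappa$.
For $m\ge0$ and $\Re\zeta\ge0$ we have $|1+\zeta m|^2\ge1+|\zeta|^2m^2$. By
the min-max principle, the ordered eigenvalues of $B\mathsf CB$ are at least
$\kappa^{-1}\varsigma_i^2$, where $\varsigma_i$ are the ordered singular
values of $X$. Theorem~\ref{weyl} with $f(\lambda)=\log(1+r^2\lambda^4)$ now
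gives
\[
|\det(1+\zeta B\mathsf CB)|^2\ge\prod_i(1+r^2\varsigma_i^4)
\ge\prod_i(1+r^2|\lambda_i|^4)=\prod_{j=1}^k\det(1+r^2\sigma_j^2Q_j^2).
\]
Together with~\eqref{det1}, this yields $|I|\le\prod_jD(r\sigma_j,g_j)$.
\end{proof}

\section{Norm estimates for the kernels}\label{sec3}

We first sum~\eqref{mainest} over the times $s_j$. Continuous and discrete
times are treated together.

\begin{lem}\label{sum}
Let $\lambda$ be either the Lebesgue measure on $(0,1)$ or the measure
$\lambda_n=n^{-1}\sum_{l=1}^{n-1}\delta_{l/n}$. Let $w_1,\dots,w_k\ge0$ be
nonincreasing, $T>0$ and $\beta\ge0$. Then
\[
T^k\!\!\int\limits_{s_1<\dots<s_k}\prod_{j=1}^kw_j(T\sigma_j)\,
d\lambda(s_1)\dots d\lambda(s_k)\le e^{\beta T}\prod_{j=1}^k\theta_{w_j}(\beta).
\]
\end{lem}

\begin{proof}
Put $u_j=T(s_j-s_{j-1})$ and $u_j'=T(1-s_j)$. Then
\begin{equation}\label{harm}
T\sigma_j=\frac{u_ju_j'}{u_j+u_j'}\ge\frac12\min(u_j,u_j'),
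\end{equation}
and $1\le e^{\beta T}\prod_je^{-\beta u_j}$. The function
$f_j(u)=e^{-\beta u}w_j(u/2)$ is nonincreasing, and
\[
e^{-\beta u_j}w_j(T\sigma_j)\le f_j\big(\min(u_j,u_j')\big)
\le f_j(u_j)+f_j(u_j').
\]
For fixed $s_{j-1}$, the integral of the right-hand side over $s_j>s_{j-1}$
against $T\,d\lambda$ is at most $2\int_0^\infty f_j=\theta_{w_j}(\beta)$. In
the discrete case this uses that $u_j$ and $u'_j$ run through positive
multiples of $T/n$ and that $f_j$ is monotone. It remains to integrate
successively over $s_k,\dots,s_1$.
\end{proof}

\begin{prop}\label{finite}
Let $V$ be a real finite mixture of weight at most $w$. Then
$e^{-\zeta(H_0+V)}$ has an amplitude $a_V$ which is continuous on
$\RR^\nu\times\RR^\nu\times\cZ$. If $\kappa\theta_w(\beta)<1$, then
\begin{equation}\label{est1}
|a_V-1|\le e^{\beta|\zeta|}\,
\frac{\kappa\theta_w(\beta)}{1-\kappa\theta_w(\beta)} .
\end{equation}
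If $V'$ is another real finite mixture of weight at most $w$, and $V-V'$ is a
finite mixture of weight at most $\tilde w$, then
\begin{equation}\label{est2}
|a_V-a_{V'}|\le e^{\beta|\zeta|}\,
\frac{\kappa\theta_{\tilde w}(\beta)}{(1-\kappa\theta_w(\beta))^2}.
\end{equation}
\end{prop}

\begin{proof}
Since $V$ is bounded, we have the Dyson expansion
\begin{equation}\label{Dyson}
e^{-\zeta(H_0+V)}=e^{-\zeta H_0}+\sum_{k=1}^\infty(-\zeta)^k
\!\!\int\limits_{0<s_1<\dots<s_k<1}\!\!T_s(V,\dots,V)\,ds .
\end{equation}
By Lemma~\ref{mainlem}, the $k$-th term has a continuous amplitude bounded by
$(M|\zeta|)^k/k!$, where $M$ is the mass of $V$. This proves the first
assertion.

For the function $w(\cdot/\kappa)$ the quantity $\theta$ equals
$\kappa\theta_w(\kappa\beta)\le\kappa\theta_w(\beta)$. So~\eqref{mainest} and
Lemma~\ref{sum} with $T=|\zeta|$ bound the same amplitude by
$e^{\beta|\zeta|}(\kappa\theta_w(\beta))^k$. Summation gives~\eqref{est1}.

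The difference $T_s(V,\dots,V)-T_s(V',\dots,V')$ is the sum of $k$ operators
$T_s(V,\dots,V,V-V',V',\dots,V')$. Hence the $k$-th terms differ by at most
$e^{\beta|\zeta|}\,k(\kappa\theta_w)^{k-1}\kappa\theta_{\tilde w}$, and
\eqref{est2} follows.
\end{proof}

For the Feynman integral we have to estimate the factor $e^{-i\eps V}$, which
is discontinuous on the collision planes. In the rest of this section we are
in case (F), $V$ is a Coulomb potential, $\zeta=it$ with a fixed $t>0$, and
$\eps=t/n\le1$. Constants may depend on $V$ and $t$, but not on $n$ or $\rho$.

We write $F\prec w$ if $F$ is the a.e.\ limit of a uniformly bounded sequence
of finite mixtures whose weights do not exceed $w$ on $[\eps/2,t]$. This
relation is additive, and (P) remains true for it. If $F_j\prec w_j$ and all
$s_j$ are multiples of $1/n$, then $T_s(F_1,\dots,F_k)$ has an amplitude $I$
with
\begin{equation}\label{closed}
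\|I\|_\infty\le\prod_{j=1}^kw_j(t\sigma_j).
\end{equation}
Indeed, $t\sigma_j\in[\eps/2,t]$ by~\eqref{harm}, and the approximating
operators converge strongly. The bound on their norms from $L^1$ to $L^\infty$
given by Lemma~\ref{mainlem} therefore passes to the limit. This
is~\eqref{closed}, because $|P_0|$ is constant.

\begin{lem}\label{slice}
There is $C>0$ such that, for $\eps\le\rho\le1$,
\[
e^{-i\eps V_\rho}-1\prec C\eps\,u^{-3/4},\qquad
e^{-i\eps V}-e^{-i\eps V_\rho}\prec C\eps\rho^{1/2}u^{-3/4}.
\]
\end{lem}

\begin{proof}
The mixtures $\eps V_\rho$, $\eps V_\eps$ and $\eps(V_\eps-V_\rho)$ have mass
at most $Z$. If $F$ has mass at most $Z$, then the power series for $e^F$ and
$(e^F-1)/F$ are mixtures of mass at most $e^Z$. Now (P) and~\eqref{Cw} give
the first relation, since $u^{-1/2}\le Cu^{-3/4}$ for $u\le t$. In the same
way, (P) and~\eqref{Ctail} give
\[
e^{-i\eps V_\eps}-e^{-i\eps V_\rho}
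=e^{-i\eps V_\rho}\big(e^{-i\eps(V_\eps-V_\rho)}-1\big)
\prec C\eps\rho^{1/2}u^{-3/4}.
\]

It remains to compare $V$ with $V_\eps$. Put
$h_\alpha(z)=\exp\big(-i\eps q_\alpha(|z|^{-1}-W_\eps(z))\big)-1$. Then
$|h_\alpha|\le2$ and
\[
\|h_\alpha\|_{L^1(\RR^3)}\le C\eps\int_{1/\eps}^\infty r^{-3}dr\le C\eps^3 .
\]
We have
\begin{equation}\label{cores}
e^{-i\eps V}-e^{-i\eps V_\eps}
=e^{-i\eps V_\eps}\sum_{J\ne\emptyset}\ \prod_{\alpha\in J}h_\alpha(z_\alpha),
\end{equation}
where $J$ runs over the nonempty sets of indices. Given $J$, choose
$J'\subset J$ so that the vectors $\omega_\alpha$, $\alpha\in J'$, form a
basis of the span of $\omega_\alpha$, $\alpha\in J$. Let $p=|J'|\ge1$. The
affine map $z_{J'}=(z_\alpha)_{\alpha\in J'}$ sends $\RR^\nu$ onto $\RR^{3p}$,
and every $z_\alpha$ with $\alpha\in J$ is an affine function of $z_{J'}$.
Hence the product in~\eqref{cores} has the form $h_J(z_{J'})$ with a bounded
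function $h_J$ satisfying $\|h_J\|_1\le C\eps^{3p}$.

For every $h\in L^1\cap L^\infty(\RR^{3p})$ we have
\begin{equation}\label{L1}
h(z_{J'})\prec C\|h\|_1\,u^{-3p/2}.
\end{equation}
To see this, convolve $h$ with the normal density of variance $\delta$. As a
function of $x$, the result is a mixture of mass $(2\pi\delta)^{-3p/2}\|h\|_1$.
Its Hessians have $3p$ eigenvalues not smaller than $c/\delta$, so
$D(u,g)\le(\delta/cu)^{3p/2}$. As $\delta\to0$, these mixtures converge to
$h(z_{J'})$ boundedly and a.e.

For $u\ge\eps/2$ we have
\[
(\eps^3u^{-3/2})^p\le C\eps^3u^{-3/2}\le C\eps^{9/4}u^{-3/4}
\le C\eps\rho^{1/2}u^{-3/4}.
\]
Thus~\eqref{cores}, \eqref{L1} and (P) complete the proof.
\end{proof}

\section{Continuity of the kernels}\label{sec4}

We come to the main results.

\begin{thm}\label{main}
Let $V\in\cG(\RR^\nu)$ be a real potential with weight $w$, and let
$H=H_0+V$ in case {\rm(F)} or {\rm(M)}.
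\begin{enumerate}
\item[$(1)$] For $\zeta\in\cZ$ the operator $e^{-\zeta H}$ has the kernel
\[
P(x,y;\zeta)=P_0(x,y;\zeta)\,a(x,y;\zeta),
\]
where $a$ is jointly continuous on $\RR^\nu\times\RR^\nu\times\cZ$.

\item[$(2)$] For all $x,y$ and every $\beta\ge0$ with
$\kappa\theta_w(\beta)<1$,
\[
|a(x,y;\zeta)-1|\le e^{\beta|\zeta|}\,
\frac{\kappa\theta_w(\beta)}{1-\kappa\theta_w(\beta)} .
\]
In particular, $a$ is bounded when $\zeta$ is bounded, and $a\to1$ uniformly
as $\zeta\to0$.

\item[$(3)$] In case {\rm(F)}, for real $t\ne0$, the operator $e^{-itH}$ maps
$L^1\cap L^2$ into the bounded continuous functions. There is $C$ such that
\[
\|e^{-itH}\|_{p,p'}\le\big(Ce^{C|t|}\,|t|^{-\nu/2}\big)^{2/p-1},
\qquad1\le p\le2 .
\]

\item[$(4)$] If $V$ is a Coulomb potential, then
\[
|a(x,y;\zeta)-1|\le12\,\kappa Z|\zeta|^{1/2}\,e^{1+144\kappa^2Z^2|\zeta|}.
\]
In case {\rm(F)} we also have, for bounded $\zeta$ and
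$\delta=|x-x'|+|y-y'|\le1/2$,
\[
|a(x,y;\zeta)-a(x',y';\zeta)|\le C\delta\log(1/\delta).
\]

\item[$(5)$] For $d\ge3$ there is $\eps_d>0$, depending only on $d$, with the
following property. If $V$ is a many-body potential~\eqref{MB} with
$\sum_\alpha\|v_\alpha\|_{\dot B^{d-2}_{1,1}}\le\eps_d$, then in case {\rm(F)}
we have $1/2\le|a|\le3/2$ everywhere. In particular,
\[
\|e^{-itH}\|_{1,\infty}\le\tfrac32\,(2\pi|t|)^{-Nd/2}
\qquad\text{for all }t\ne0 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
(1), (2) Apply Proposition~\ref{finite} to the potentials $V_\rho$. Their
weights are at most $w$. For $\rho'<\rho$, the weight of $V_{\rho'}-V_\rho$ is
at most $w^\rho$. On a bounded subset of $\cZ$ we can fix $\beta>0$ with
$\kappa\theta_w(\beta)\le1/2$. By~\eqref{est2}, the amplitudes $a_{V_\rho}$
converge there uniformly to a continuous function $a$, and
\begin{equation}\label{conv}
|a-a_{V_\rho}|\le4\kappa e^{\beta|\zeta|}\,\theta_{w^\rho}(\beta).
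\end{equation}
By Lemma~\ref{sa}, $P_0a$ is the kernel of $e^{-\zeta H}$. The
bound~\eqref{est1} passes to the limit. For the last assertion of (2), take
$\beta=1/|\zeta|$.

\medskip

(3) The case $p=1$ follows from (2), and the continuity of $e^{-itH}f$ follows
by dominated convergence. The other values of $p$ are obtained by
interpolation with $\|e^{-itH}\|_{2,2}=1$.

\medskip

(4) Take $\beta=\max(144\kappa^2Z^2,1/|\zeta|)$. By~\eqref{Cw},
$\kappa\theta_w(\beta)\le\min(1/2,\,6\kappa Z|\zeta|^{1/2})$. So (2) gives the
first bound.

For the second bound, note that~\eqref{kickf} depends on $(x,y)$ only through
the points $\gamma(s_j)$. Passing from $(x,y)$ to $(x',y')$ therefore amounts
to replacing each $F_j$ by a translate $F_j(\cdot+h_j)$ with $|h_j|\le\delta$.
Translation does not change the weight. Put $g_r(z)=e^{-r^2|z|^2/2}$ and let
$h\in\RR^3$, $|h|\le\delta$. Then
\[
h\cdot\nabla g_r=2\,e^{-r^2|z|^2/4}\ h\cdot\nabla e^{-r^2|z|^2/4},
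\]
and the last factor is the Fourier transform of a measure of total variation
at most $C\delta r$. Integrating along a segment, or else estimating the two
terms separately, we see that $g_r(\cdot+h)-g_r$ is a mixture of mass at most
$C\min(1,\delta r)$ with Hessians at least $r^2/2$. Hence
$V_\rho(\cdot+h_j)-V_\rho$ is a finite mixture of weight at most
\[
C\int_0^\infty\frac{\min(1,\delta r)}{(1+u^2r^4)^{3/4}}\,dr
\le\tilde w(u):=C\min\big(u^{-1/2},\delta u^{-1}\big).
\]
For $\beta\ge1$ we have $\theta_{\tilde w}(\beta)\le C\delta\log(1/\delta)$.
The telescoping argument which proved~\eqref{est2} now gives the required
bound for $a_{V_\rho}$, uniformly in $\rho$. Let $\rho\to0$.

\medskip

(5) By Lemma~\ref{ex}, $\theta_w(0)\le C_d\eps_d$. Choose $\eps_d=1/(3C_d)$
and apply (2) with $\beta=0$.
\end{proof}

\begin{rem}
For $N=1$ and $V=q/|x|$ in case (F), the first term of~\eqref{Dyson} can be
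computed at $x=y=0$. The other terms contribute $O(|\zeta|)$, and we get
\begin{equation}\label{hyd}
a(0,0;\zeta)=1-q\sqrt{2\pi\zeta}+O(|\zeta|),\qquad\zeta\to0 .
\end{equation}
So the power $|\zeta|^{1/2}$ in (4) cannot be improved. Some restriction on
the coupling is needed in (5), because a bound state prevents any decay in
time.
\end{rem}

We turn to the path integral. The oscillatory integral~\eqref{Res2} is
understood, as usual, as the kernel of the operator
\[
U_n(t)=\big(e^{-i\eps H_0}e^{-i\eps V}\big)^{n-1}e^{-i\eps H_0},
\qquad\eps=t/n .
\]

\begin{thm}\label{feyn}
Let $H=-\frac12\Delta+V$ with a Coulomb potential $V$, and let $t>0$. For
$n\ge t$ the operator $U_n(t)$ has a bounded continuous kernel $P_n(x,y)$, and
\[
\lim_{n\to\infty}\ \sup_{x,y\in\RR^{3N}}\big|P_n(x,y)-P(x,y;it)\big|=0 .
\]
\end{thm}

\begin{proof}
\emph{Step 1: existence and continuity.} Put $F=e^{-i\eps V}-1$. Expanding the
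product, we get the finite sum
\begin{equation}\label{DysonD}
U_n(t)=e^{-itH_0}+\sum_{k\ge1}\ \sum_{s_1<\dots<s_k}T_s(F,\dots,F),
\qquad s_j\in\Lambda_n:=\Big\{\frac1n,\dots,\frac{n-1}n\Big\}.
\end{equation}
By Lemma~\ref{slice} and~\eqref{closed}, $U_n(t)$ has a bounded amplitude
$a_n$. Replace each $h_J$ in~\eqref{cores} by its convolution with a normal
density of variance $\delta$. Then $F$ becomes a finite mixture, and the
amplitude of~\eqref{DysonD} is continuous by Lemma~\ref{mainlem}. The
convolutions tend to $h_J$ in $L^1$. So~\eqref{L1}, applied to the
differences, and~\eqref{closed} show that these amplitudes converge to $a_n$
in $L^\infty$ as $\delta\to0$. Thus $a_n$ can be chosen continuous.

\medskip

\emph{Step 2: removal of the singularities.} Let $\eps\le\rho\le1$. Denote by
$a_{n,\rho}$ the amplitude of $U_n(t)$ with $V$ replaced by $V_\rho$, and put
$F_\rho=e^{-i\eps V_\rho}-1$. By Lemma~\ref{slice} there is a function
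$w_0(u)=Cu^{-3/4}$ such that
\[
F\prec\eps w_0,\qquad F_\rho\prec\eps w_0,\qquad
F-F_\rho\prec\eps\rho^{1/2}w_0 .
\]
Fix $\beta$ with $\theta_{w_0}(\beta)\le1/2$. We telescope in~\eqref{DysonD}
as in the proof of~\eqref{est2}. Then~\eqref{closed} and Lemma~\ref{sum} with
$\lambda=\lambda_n$ and $T=t$ give
\[
\|a_n-a_{n,\rho}\|_\infty\le e^{\beta t}\rho^{1/2}\sum_{k\ge1}k2^{-k}
=2e^{\beta t}\rho^{1/2}.
\]
By~\eqref{conv} and~\eqref{Ctail}, also
$\|a-a_{V_\rho}\|_\infty\le C\rho^{1/2}$. It therefore suffices to prove that
$a_{n,\rho}\to a_{V_\rho}$ uniformly for each fixed $\rho$.

\medskip

\emph{Step 3: the regularized potential.} We have
$W_\rho(z)=\int_{\RR^3}e^{i\eta\cdot z}\psi(\eta)\,d\eta$ with $\psi\ge0$ and
$\|\psi\|_1\le1/\rho$. Fix indices $\alpha_1,\dots,\alpha_k$. For
$s\in[0,1]^k$ and $z\in\RR^{3k}$ put
\[
\Phi(s,z)=\int\exp\Big(i\sum_j\eta_j\cdot z_j-\frac{it}2\sum_{j,l}
G_{jl}\,(\omega_{\alpha_j}\cdot\omega_{\alpha_l})\,\eta_j\cdot\eta_l\Big)
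\prod_j\psi(\eta_j)\,d\eta ,
\]
and let $z(s)$ have the components $z_{\alpha_j}(\gamma(s_j))$. Expand each
factor $e^{-i\eps V_\rho}$ in its power series and use Lemma~\ref{kick}. In
case (F) that lemma also covers coinciding times, since the corresponding
frequencies simply add. We obtain
\[
a_{n,\rho}=\sum_{k\ge0}\frac{(-it)^k}{k!}\sum_{\alpha_1,\dots,\alpha_k}
q_{\alpha_1}\cdots q_{\alpha_k}\ \frac1{n^k}\sum_{s\in\Lambda_n^k}\Phi(s,z(s)).
\]
By~\eqref{Dyson}, $a_{V_\rho}$ is given by the same formula with the Riemann
sum replaced by the integral over $[0,1]^k$. Since $|\Phi|\le\rho^{-k}$, it is
enough to prove that each Riemann sum converges uniformly in $x$ and $y$.

The function $\Phi(s,\cdot)$ is the Fourier transform of an element of
$L^1(\RR^{3k})$ which depends continuously on $s$. Hence $\Phi$ is uniformly
continuous, and
\[
\Phi^*(R):=\sup\{|\Phi(s,z)|:\ s\in[0,1]^k,\ |z|\ge R\}\to0,\qquad R\to\infty .
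\]
Each component of $z(s)$ is an affine function of one variable $s_j$. Fix
$R>0$. For those $(x,y)$ for which all $k$ slopes have modulus at most $R^2$,
the functions $s\mapsto\Phi(s,z(s))$ form a bounded equicontinuous family. So
the Riemann sums converge uniformly on this set. If the $j$-th slope has
modulus greater than $R^2$, then $|z(s)|\ge R$ unless $s_j$ lies in a certain
interval of length $2/R$. In that case both the sum and the integral are
bounded by $\Phi^*(R)+\rho^{-k}(2/R+1/n)$. Letting $n\to\infty$ and then
$R\to\infty$ finishes the proof.
\end{proof}

\begin{rem}
Theorem~\ref{feyn} has no counterpart in imaginary time. If the system
contains an attracting pair, then $e^{-\eps V}$ is not locally integrable, and
the time-sliced Wiener integral is infinite for every $n\ge2$.
\end{rem}

The bounds at complex times also control the spectral projections. Let
$\cN(E;x)$ be the value at $(x,x)$ of the continuous kernel of the spectral
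projection of $H$ for $(-\infty,E]$. This kernel exists, and
$P(x,x;\zeta)=\int e^{-\zeta E}\,d\cN(E;x)$ for $\Re\zeta>0$,
see~\cite{Sim,BLM}. Pointwise Weyl laws with the remainder below were obtained
in~\cite{FS} in dimension three and in~\cite{HZ} for potentials in $L^\nu$.
Neither covers Coulomb systems with $N\ge2$.

\begin{corol}\label{spec}
Let $H=-\frac12\Delta+V$ with a Coulomb potential $V$, and let $\nu=3N$. Then,
uniformly in $x\in\RR^\nu$ and $E\ge1$,
\begin{gather*}
\cN(E+1;x)-\cN(E;x)\le CE^{\nu/2-1},\\
\cN(E;x)=\frac{(E/2\pi)^{\nu/2}}{\Gamma(\nu/2+1)}+O\big(E^{(\nu-1)/2}\big).
\end{gather*}
\end{corol}

\begin{proof}
Put $\zeta=E^{-1}+it$. Choose $\chi_0\in C_0^\infty(\RR)$ so that
$f(v)=\int\chi_0(t)e^{-itv}dt$ is nonnegative, with $f\ge1$ on $[0,1]$. By
Theorem~\ref{main}(2),
\[
\int f(E'-E)\,e^{-E'/E}\,d\cN(E';x)=\int\chi_0(t)e^{itE}P(x,x;\zeta)\,dt
\le C\int_\RR|\zeta|^{-\nu/2}dt .
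\]
The last integral equals $CE^{\nu/2-1}$, which proves the first bound.

Next take $\chi\in C_0^\infty(\RR)$ equal to one near zero, and put
\[
\Theta(E')=\frac1{2\pi}\int\chi(t)\,\frac{e^{\zeta(E-E')}}{\zeta}\,dt .
\]
With $\chi$ replaced by $1$, this would be the indicator function of $E'<E$.
The function $\Theta$ is uniformly bounded on half-lines $E'\ge\mathrm{const}$.
Integrating by parts in the term with $1-\chi$, we see that on such a
half-line $\Theta$ differs from the indicator of $E'\le E$ by at most
$C_M(1+|E-E'|)^{-M}$, for every $M$. Since $\cN(1;x)\le CP(x,x;1)\le C$, the
first bound gives
\[
\cN(E;x)=\int\Theta\,d\cN+O(E^{\nu/2-1}).
\]
The same holds for the function $\cN_0$ of the free operator, which is the
asserted main term. Finally, by Theorem~\ref{main}(4),
\[
\Big|\int\Theta\,d(\cN-\cN_0)\Big|
\le C\int|\chi(t)|\,\frac{|(P-P_0)(x,x;\zeta)|}{|\zeta|}\,dt
\le C\int_\RR|\zeta|^{-(\nu+1)/2}dt,
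\]
and the last integral equals $CE^{(\nu-1)/2}$.
\end{proof}

By~\eqref{hyd}, the remainder is not $o(E^{(\nu-1)/2})$ for the hydrogen atom
at the nucleus.

\section{Concluding remarks}\label{sec5}

Lemma~\ref{mainlem} allows a different mixture at each time $s_j$, and its
bound involves neither the centers nor the modulations of the Gaussians.
Consequently~\eqref{est1} holds, with the same proof, for the propagator of a
time-dependent potential given by a measurable family of finite mixtures with
bounded masses and a common bound for the weights. For instance, the bound
in~\eqref{Res1} holds for the regularized Coulomb potentials $V_\rho$ with
nuclei moving along arbitrary measurable paths. The constants depend neither
on the paths nor on $\rho$.

Several questions remain open. The factor $e^{C|t|}$ in~\eqref{Res1} comes
from summing absolute values, and we do not know the true behavior at large
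times when bound states are present. In a magnetic field we have not passed
the first focal time, since the matrix $\mathsf C$ of Lemma~\ref{kick} is then
no longer positive. The class $\cG$ contains every Kato potential which is a
completely monotone function of $|z|^2$, but we do not know whether all
compactly supported Kato pair potentials in $\RR^3$ give a bounded many-body
kernel.

Finally, unlike the results of~\cite{BGP}, Theorem~\ref{main} cannot hold on
all manifolds of bounded geometry. Already on the circle, the free propagator
has a finite sum of point masses as its kernel at rational multiples of its
period. Manifolds on which geodesics escape to infinity without focusing, such
as the hyperbolic spaces, are the natural next case.

\end{document}
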